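\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Limit-periodic potentials in any dimension]{The Bethe--Sommerfeld Property and Absolute Continuity for Limit-Periodic Potentials in Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H=(-\Delta)^l+V$ act in $L_2(\R^d)$, where $l\ge1$ and $V$ is a sum of periodic potentials whose norms decay like $\exp(-q^\eta)$ in the period $q$. If $V$ is smooth, $d\ge2$ and $\eta>d-1$, then the spectrum contains a semiaxis and is purely absolutely continuous there. For $2l>d$ and an explicit range of $\eta$, no smoothness is needed. The whole spectrum is purely absolutely continuous if $\eta>2d$, or if $V$ is smooth and $\eta>d$. This can fail for every $\eta<1$.
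\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the operator
\begin{equation}
H=(-\Delta)^l+V(x)
\end{equation}
in $L_2(\R^d)$, with an integer $l\ge1$ and a limit-periodic potential
\begin{equation}\label{V}
V=\sum_{r=1}^\infty V_r,\qquad \|V_r\|_\infty\le \hat C\exp(-q_r^{\eta}).
\end{equation}
Here $V_r$ is real and $q_r\Gamma$-periodic, $\Gamma\subset\R^d$ is an arbitrary lattice, and $q_1<q_2<\dots$ are positive integers, each dividing the next. We call $V$ \emph{smooth} if all derivatives of the sum $V$ are bounded.

In dimension one, fast periodic approximation gives purely absolutely continuous spectrum, typically a Cantor set \cite{AS,PT}. For $d\ge2$ and smooth periodic $V$, the spectrum of $-\Delta+V$ contains a semiaxis, as conjectured by Bethe and Sommerfeld \cite{P,Ve}. Without a condition on the rate of approximation, a limit-periodic potential can have spectrum of measure zero in any dimension \cite{DFG}.

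The closest results are those of Karpeshina and Lee, for $d=2$ and doubling orthogonal periods. In \cite{KL1} they prove that the spectrum contains a semiaxis when $l\ge6$ and $\eta>2+64/(2l-11)$, and they construct eigenfunctions close to plane waves. In \cite{KL2} they show that this branch of the spectrum is absolutely continuous. In \cite{KL3} they treat $l=1$, with $\eta$ large and the $V_r$ trigonometric polynomials with frequencies in a fixed disk. Skriganov and Sobolev \cite{SS} allow some higher dimensions, but require $V$ to be periodic in one direction. Generic quasi-periodic trigonometric polynomials are treated in all dimensions in \cite{KPS}. None of these papers excludes singular spectrum. Kr\"uger \cite{Kr} excludes it for discrete limit-periodic operators on $\Z^d$ with sufficiently fast approximation.

We prove the following three results.

\begin{theorem}\label{T1}
Let $d\ge2$, and suppose that one of the following holds:
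\begin{enumerate}
\item[(a)] $V$ is smooth and $\eta>d-1$;
\item[(b)] $2l>d$ and $\eta>\dfrac{4l(d-1)}{4l-2d-1}$.
\end{enumerate}
Then there is $\lambda_*$ such that $[\lambda_*,\infty)\subset\sigma(H)$, and the spectrum of $H$ in $(\lambda_*,\infty)$ is purely absolutely continuous.
\end{theorem}

\begin{theorem}\label{T2}
Let $d\ge1$. If $\eta>2d$, or if $V$ is smooth and $\eta>d$, then the whole spectrum of $H$ is purely absolutely continuous.
\end{theorem}

\begin{theorem}\label{T3}
Let $l=1$, $d\ge1$ and $0<\eta<1$. There is a smooth potential \eqref{V} with $q_r=2^r$ for which $H$ has an eigenvalue.
\end{theorem}

Part (a) of Theorem \ref{T1} covers the Schr\"odinger operator in every dimension $d\ge2$. For $d=2$ it includes the potentials of \cite{KL3} and asks only for $\eta>1$. Part (b) for $d=2$ reads $l\ge2$, $\eta>4l/(4l-5)$, which includes the range of \cite{KL1,KL2}. For instance, at $l=6$ the condition $\eta>66$ becomes $\eta>24/19$. Theorem \ref{T3} shows that the exponent for smooth potentials in Theorem \ref{T2} is optimal when $d=l=1$.

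For $d\ge2$ we do not know the optimal exponents. We do not obtain the semiaxis for non-smooth $V$ when $2l\le d$. Our method also does not construct the almost plane waves of \cite{KL1,KL3}.

Here is the idea of the proof. The spectrum of a periodic operator contains $\lambda$ if the number of Bloch eigenvalues below $\lambda$ is a non-constant function of the quasimomentum. This function jumps across the isoenergetic surface. When the period is enlarged, the surface is cut into pieces, which are translated into a smaller cell. A gap can open if these pieces cancel. The Swiss cheese method of \cite{KL1} rules this out by following individual resonances. We attach instead a single number to the surface, its \emph{curvature index}: roughly, the area of the convex part minus the area of the concave part. Cutting, translation and cancellation leave the index unchanged. Dubins, Hirsch and Karush \cite{DHK} used an invariant of this kind to show that a disk is not scissor congruent to a square. We show that the index is positive at the first step, and that its later changes are summable if the density of states is sufficiently continuous. The same continuity yields absolute continuity of the spectrum.

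Several other ingredients come from earlier work. The comparison of resonant and non-resonant regions by size is in the spirit of \cite{P}, and Lemma \ref{geom} is a version of Bourgain's separation lemma \cite{B1}. Complex quasimomenta go back to Thomas \cite{Th}. Cartan's estimate was applied to limit-periodic operators in \cite{Kr}. Semialgebraic approximation and Fourier bounds for subharmonic functions are used as in \cite{B2}.

Section \ref{S2} introduces the periodic approximations and the index. Sections \ref{S3} and \ref{S4} contain the first and the general step of the procedure. The semiaxis is obtained in Section \ref{S5} and absolute continuity in Section \ref{S6}. The appendices prove two lemmas and Theorem \ref{T3}.

Constants $C,c>0$ may depend on $d,l,\eta,\Gamma,V$ and on the number $s$ fixed in Section \ref{S3}. Those in exponents do not depend on the auxiliary parameters $\theta,\varkappa,A$, unless this is stated. How large $\rho$ or $L$ must be may depend on all these parameters.

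\section{Periodic Approximations and Their Isoenergetic Surfaces}\label{S2}

\subsection{Bloch operators}
Fix a basis $e_1,\dots,e_d$ of the dual lattice $\Gamma^*$. Cubes, Lebesgue measure and partial derivatives in momentum space refer to this basis, while $|\xi|$ and $\xi\cdot\xi$ are Euclidean. Put
\[
h(\xi)=(\xi\cdot\xi)^l,\qquad \Lambda_Q=Q^{-1}\Gamma^*,\qquad K_Q=[0,1/Q)^d .
\]
Throughout, $W$ is a real $Q\Gamma$-periodic function with $\|W\|_\infty\le C_0:=\|V\|_\infty+1$. The operator $(-\Delta)^l+W$ is the direct integral over $k\in K_Q$ of
\[
H_W(k)=\bigl\{h(k+p)\delta_{pp'}+\hat W(p-p')\bigr\}_{p,p'\in\Lambda_Q}.
\]
Let $\lambda_j(k)$ be its eigenvalues, and $N_W(E,k)$ the number of those not exceeding $E$. For $\rho\ge1$ we have $N_W(5\rho^{2l},k)\le C(\rho Q)^d$.

Let $Q'$ be a multiple of $Q$. The \emph{folding} of a function $f$ on $K_Q$ is the function $\sum_{b\in\Lambda_{Q'}\cap K_Q}f(k+b)$ on $K_{Q'}$. Folding does not increase the $L_1$-norm. Replacing $Q$ by $Q'$ replaces $N_W(E,\cdot)$ by its folding. Hence the measure $\mathfrak n_W$ with distribution function $\int_{K_Q}N_W(E,k)\,dk$ does not depend on $Q$.

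For large $L$, let $W_L$ be the sum of all $V_r$ with $q_r^\eta\le2L$, and let $Q_L$ be the largest of these $q_r$. Then
\begin{equation}\label{WL}
\|V-W_L\|_\infty\le e^{-L},\qquad Q_L\le(2L)^{1/\eta},\qquad Q_L\mid Q_{L'}\ \ (L\le L').
\end{equation}
By the min-max principle, $\mathfrak n_{W_L}$ converges vaguely to a measure $\mathfrak n$, the density of states of $H$. Write
\[
\beta(\delta)=\beta_\lambda(\delta)=\mathfrak n\bigl([\lambda-\delta,\lambda+\delta]\bigr),
\]
and define $\beta_W$ in the same way from $\mathfrak n_W$. The same principle gives, for $\|V-W\|_\infty\le\eps$,
\begin{equation}\label{sand}
\beta_W(\delta)\le\beta(\delta+2\eps),\qquad \beta(\delta)\le\beta_W(\delta+2\eps).
\end{equation}
It also gives $\|N_W(\lambda,\cdot)-N_{W'}(\lambda,\cdot)\|_1\le\beta_W(\|W-W'\|_\infty)$ on a common cell.

\subsection{Determinants}
Let $\rho$ be large. For $|\im\xi|\le c\rho$ we have $|h(\xi)+\rho^{2l}|\ge c(|\re\xi|+\rho)^{2l}$. So for $|\im k|\le c\rho$ and $|\zeta|\le2\rho^{2l}$, the operator $(\zeta+\rho^{2l})(H_W(k)+\rho^{2l})^{-1}$ lies in the Schatten class $\mathbf S_{d+1}$. Its eigenvalues $w_j$ satisfy
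\[
\sum_j|w_j|^{d+1}\le M:=C(\rho Q)^d .
\]
The regularized determinant \cite[Ch.~9]{Si}
\[
D_\zeta(k)=\prod_j(1-w_j)\exp\bigl(w_j+\dots+w_j^d/d\bigr)
\]
is holomorphic and $\Lambda_Q$-periodic in $k$, and $\log|D_\zeta|\le CM$. It vanishes exactly when $\zeta$ is an eigenvalue of $H_W(k)$. For real $k$,
\begin{equation}\label{det}
\log|D_\zeta(k)|=\sum_{\lambda_j(k)\le5\rho^{2l}}\log\frac{|\lambda_j(k)-\zeta|}{\rho^{2l}}+\mathcal R_k(\zeta),\qquad |\mathcal R_k|+|\nabla_\zeta\mathcal R_k|\le CM,
\end{equation}
because the remaining eigenvalues have $|w_j|\le1/2$.

\subsection{Semialgebraic models}
A subset of $\R^n$ has \emph{complexity at most} $X\ge2$ if it is a Boolean combination of sign conditions on at most $X$ polynomials of degree at most $X$. The complexity of a function is that of its graph. The dimension $n$ will always be bounded in terms of $d$. We use these consequences of cylindrical decomposition and quantifier elimination \cite[Ch.~5, 11, 14]{BPR}, for objects of complexity at most $X$.
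\begin{enumerate}
\item Anything defined from them by a first-order formula with a bounded number of variables has complexity at most $X^C$. This covers projections, limits and derivatives.
\item A subset of $\R$ consists of at most $X^C$ points and intervals. After deleting $X^C$ points, a function of one variable is $C^2$ and monotone on each remaining interval.
\item A set has a section of complexity at most $X^C$ over any coordinate projection.
\end{enumerate}

\begin{lemma}\label{model}
Let $\rho,L\ge2$ and $X=\rho QL$. The cell $K_Q$ splits into at most $X^C$ cubes with the following property. On each cube there are isometries $U(k)$ onto a spectral subspace of $H_W(k)$, and a Hermitian polynomial matrix $\cM(k)$ of size and degree at most $X^C$, such that
\[
\|U(k)^*H_W(k)U(k)-\cM(k)\|\le e^{-L}.
\]
The subspace corresponds to the lowest eigenvalues, including all those below $2\rho^{2l}$. If $\psi_k\in\ell^2(\Lambda_Q)$ is holomorphic and bounded by $X^d$ for $|\im k|\le1$, then $\|U(k)^*\psi_k-v(k)\|\le e^{-L}$ for a polynomial vector $v$ of degree at most $X^C$.
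\end{lemma}

\begin{proof}
Fix $k_0$. By counting, some point of $[2\rho^{2l},2\rho^{2l}+1]$ is at distance at least $X^{-C}$ from $\sigma(H_W(k_0))$. Draw a contour through this point around the spectrum below it. By the Neumann series, the corresponding Riesz projection $P(k)$ is holomorphic in a polydisk of radius $X^{-C}$ about $k_0$. Moreover, $\|P(k)-P(k_0)\|\le1/2$ and $\|H_W(k)P(k)\|\le X^C$ there.

Let $U_0$ be an isometry onto the range of $P(k_0)$, and put $U=PU_0(U_0^*PU_0)^{-1/2}$. For real $k$ this is an isometry onto the range of $P(k)$. Both $U^*H_WU$ and $U^*\psi_k$ extend holomorphically to the polydisk, with bound $X^C$. On a polydisk $2d$ times smaller, take their Taylor polynomials of degree $C(L+\log X)$.
\end{proof}

Let $\mu_j(k)$ be the ordered eigenvalues of $\cM(k)$. By Descartes' rule of signs, the number of $\mu_j(k)\le E$ is determined by the signs of the coefficients of $x\mapsto\det(\cM(k)-E-x)$. So each $\mu_j$ has complexity at most $X^C$.

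For $\lambda=\rho^{2l}$ and $W=W_L$, define $f_L(k)=\#\{j:\mu_j(k)\le\lambda\}$ on $K_{Q_L}$. Its size and complexity are at most $(\rho L)^C$, and
\begin{equation}\label{fL}
N_{W_L}(\lambda-e^{-L},k)\le f_L(k)\le N_{W_L}(\lambda+e^{-L},k).
\end{equation}

\subsection{The curvature index}
Let $d\ge2$. Write $k=(t,z)$, where $t$ is the coordinate along $e_1$ and $z\in\R^{d-1}$. In this subsection and in Section \ref{S3}, a prime on a function of $z$ denotes $\partial/\partial z_1$.

Let $f:K_Q\to\Z$ be semialgebraic. For almost every $z$, the function $f(\cdot,z)$ has finitely many jumps $t_a(z)\in(0,1/Q)$, and these depend smoothly on $z$ nearby. Put $J_a=f(t_a-0,z)-f(t_a+0,z)$ and
\begin{equation}
\Phi(f)=\int\sum_aJ_a\,\phi(-t_a'')\,dz,\qquad \phi(x)=\max\bigl(-1,\min(1,\rho^2x)\bigr).
\end{equation}
Two graphs have the same second derivative almost everywhere on the set where they coincide. Hence $\Phi$ \emph{is additive in $f$}. Jumps across hyperplanes $t=\mathrm{const}$ contribute nothing. Hence $\Phi$ \emph{is invariant under folding}. Clearly $\Phi$ vanishes on constants.

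A jump of size $J=\pm1$ across a $C^2$ graph $t=\tau(z)$ is called \emph{convex} if $J\tau''\le-2\rho^{-2}$ on that graph. A convex jump contributes $1$ to the integrand.

\begin{lemma}\label{comp}
Let $X\ge\rho$ and $0<\eps<1$. Let $f:K_Q\to\Z$ have size and complexity at most $X$. Let $F:K_Q\to\Z$ be a step function of $t$ for almost every $z$, with $\|f-F\|_1\le\eps^2$. Suppose some convex jumps of $F$ are selected, lying on at most $X$ graphs over cubes. Let $G$ and $\cV$ be the integrals over $z$ of the number of selected jumps and of the total variation of $F(\cdot,z)$. Then
\[
\Phi(f)\ge2G-\cV-X^C\eps^{1/4}.
\]
In particular, taking $F=0$ and $\pm f$,
\begin{equation}\label{stab}
|\Phi(f)|\le X^C\|f\|_1^{1/8}.
\end{equation}
\end{lemma}

\begin{proof}
On each line $z=\mathrm{const}$, mark the jumps of $f$, the selected jumps of $F$, and the two ends. The ends have $t''=0$. Split the marked points into groups at all gaps longer than $\eps$. Each group has diameter at most $X^C\eps$. Discard $z$ if one of the following occurs:
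\begin{enumerate}
\item $\int|f-F|\,dt>\eps/2$;
\item a group contains two points, each a jump of $f$ or an end, with $|t_a''-t_b''|>\eps^{1/2}$;
\item a group contains a selected jump of size $J$ and a point $t_a$ with $Jt_a''>-\rho^{-2}$.
\end{enumerate}
The first set has measure at most $2\eps$. For the other two, fix $z_2,\dots,z_{d-1}$ and a pair of graphs. The condition on the second derivatives confines $z_1$ to at most $X^C$ intervals. On each, the difference $u$ of the two graphs satisfies $|u''|\ge m$, with $m=\eps^{1/2}$ or $m=\rho^{-2}$. On such an interval $\{|u|\le\delta\}$ has length at most $4\sqrt{\delta/m}$. So the discarded set has measure at most $X^C\eps^{1/4}$, and its effect is within the stated error.

Take any other $z$. As $f$ and $F$ are integer-valued, each gap between groups contains a point of continuity where $f=F$. These points cut the line into segments. A group containing an end has no selected jumps and contributes $O(X^C\eps^{1/2})$. Any other group contributes $\phi_0J_0+O(X^C\eps^{1/2})$, where $J_0$ is the net jump of $F$ on its segment and $|\phi_0|\le1$. If the group contains selected jumps, they all have the same size $J$, and we may take $\phi_0=J$. Thus $\phi_0J_0$ is at least twice the number of selected jumps minus the variation of $F$ on the segment. Sum over the groups and integrate in $z$.
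\end{proof}

\section{The First Approximation}\label{S3}

Assume the hypotheses of Theorem \ref{T1}, and let $\lambda=\rho^{2l}$ be large. Fix $s$ slightly larger than $(d-1)/(\eta-d+1)$. Then
\begin{equation}\label{s}
s\eta>(1+s)(d-1).
\end{equation}
In case (b) the condition on $\eta$ lets us also require
\begin{equation}\label{sb}
(1+s)(2d+1)<4l,\qquad s\eta<2l.
\end{equation}
Put $L_0=\rho^{s\eta}$, and let $\theta>0$ be a sufficiently small fixed number. This section proves the following statement.

\begin{proposition}\label{first}
For all large $\rho$:
\begin{enumerate}
\item[(i)] $\beta(e^{-L_0/4})\le\rho^{-sd-\theta}$ and $\int_0^{L_0}\beta(e^{-L})\,dL\le C\rho^d$.
\item[(ii)] If $\beta(e^{-L_0})\le L_0^{-A}$, where $A$ is a sufficiently large constant, then $\Phi(f_{2L_0})\ge c\rho^{d-1}$.
\end{enumerate}
\end{proposition}

\subsection{Perturbation formulae}
For $\cB\subset\Lambda_Q\setminus\{0\}$, let $H_\cB(\xi)$ be the compression of $H_W(\xi)$ to $\{0\}\cup\cB$. Let $\rho^\theta\le g\le\rho^{2l-1}$. For $|\xi_0|=\rho$ put $\Delta_b=|h(\xi_0+b)-\lambda|$. We call $\xi_0$ \emph{non-resonant} if
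\begin{equation}\label{nr}
\Delta_b\ge g\quad(b\in\cB),\qquad \Sigma:=\sum_{b\in\cB}\frac{|\hat W(b)|^2}{\Delta_b}\le\rho^{-\theta}\frac{g^2}{\lambda}.
\end{equation}

\begin{lemma}\label{pert}
Let $\xi_0$ be non-resonant and $r=cg\rho^{1-2l}$. For $|\xi-\xi_0|\le r$, the operator $H_\cB(\xi)$ has exactly one eigenvalue $E(\xi)$ within $g/4$ of $\lambda$, and $|E-h|\le C_0+1$. For almost every $z$, all jumps of the indicator of $\{E\le\lambda\}$ in this ball are convex.

If also $|\xi_0\cdot e_1|\ge\sigma\rho$ with a fixed $\sigma>0$, then $E(\xi_0+te_1)=\lambda$ for some $t=O(\rho^{1-2l})$. Near this point, $\{E=\lambda\}$ is a graph over a cube of side comparable to $r$.
\end{lemma}

\begin{proof}
For complex $\xi$ with $|\xi-\xi_0|\le2r$ we have $|h(\xi)-\lambda|\le g/8$ and $|h(\xi+b)-h(\xi_0+b)|\le\Delta_b/8$. Since $\|W\|_\infty=o(g)$, the circle $|E-\lambda|=g/4$ encloses one simple eigenvalue, which is holomorphic in $\xi$. Let $\tilde H$ be the compression to $\cB$, and $w=(\hat W(b))_{b\in\cB}$. The Schur complement formula gives
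\[
E=h(\xi)+\hat W(0)-\langle w,(\tilde H-E)^{-1}w\rangle .
\]
With $\Delta=\operatorname{diag}(\Delta_b)$, the Neumann series gives $\|\Delta^{1/2}(\tilde H-E)^{-1}\Delta^{1/2}\|\le C$. So the last term is $O(\Sigma)$, and $\Sigma\le C/g$. By Cauchy's inequalities and \eqref{nr}, for $|\xi-\xi_0|\le r$,
\[
\nabla(E-h)=O(\rho^{2l-1-\theta}),\qquad \nabla^2(E-h)=O(\rho^{2l-2-\theta}).
\]
Hence $\nabla^2E\ge c\rho^{2l-2}$ as a quadratic form. At a point of $\{E=\lambda\}$ with $\partial_tE\ne0$, the jump is $J=\operatorname{sign}\partial_tE$. Differentiating $E(\tau(z),z)=\lambda$ twice gives
\[
J\tau''=-\partial_v^2E/|\partial_tE|\le-c/\rho,\qquad v=e_2+\tau'e_1 .
\]
The last assertions follow from $|\partial_tE|\ge c\sigma\rho^{2l-1}$ and the implicit function theorem.
\end{proof}

Let $Z=c_0\rho^{d-1}$ be the measure of the projection of the sphere $|\xi_0|=\rho$ to the $z$-space, counted with multiplicity. Fix $\sigma$ so that the part $|\xi_0\cdot e_1|<\sigma\rho$ accounts for at most $Z/20$. Call the non-resonant points outside this part \emph{good}. Let $\PP$ be the normalized measure on the sphere. If the resonant set has $\PP$-measure $o(1)$, then the good points account for at least $0.9Z$.

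The inequality $\Delta_b\le x$ confines the cosine of the angle between $\xi_0$ and $b$ to an interval of length $u=x\rho^{1-2l}/|b|$ centered at $-|b|/2\rho$. Therefore, for $0<|b|\le3\rho$,
\begin{equation}\label{slab}
\PP\{\Delta_b\le x\}\le
\begin{cases}
Cu,& d\ge3\ \text{ or }\ |b|\le\rho,\\[2pt]
C\min\bigl(u^{1/2},\ u\,\bigl|1-|b|/2\rho\bigr|^{-1/2}\bigr),& d=2,\ |b|>\rho.
\end{cases}
\end{equation}
For $|b|>3\rho$ we have $\Delta_b\ge\lambda$.

\subsection{Smooth potentials}\label{smooth}
Let $R=\rho^\theta$, and let $\varkappa$ be a large number. Take a real Schwartz function $\varphi$ whose Fourier transform equals $1$ near the origin and vanishes outside the unit ball. Let $W$ be the convolution of $W_{(\log\rho)^2}$ with $R^d\varphi(Rx)$. Since $V$ is smooth,
\begin{equation}\label{trig}
\|V-W\|_\infty\le\rho^{-\varkappa},\qquad \hat W(b)=0\ \ (|b|>R),\qquad Q\le(\log\rho)^C.
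\end{equation}

\begin{lemma}[Geometric Lemma]\label{geom}
Let $\ell\ge2$. Let $S\subset k+\Lambda_Q$ be a set on which $\bigl||\xi|^2-\rho^2\bigr|\le\ell$. If any two points of $S$ are joined by a chain in $S$ with steps at most $\ell$, then $\operatorname{diam}S\le(\ell Q)^C$.
\end{lemma}

The proof is in Appendix \ref{A1}.

Divide $K_Q$ into equal cubes $B$ with side comparable to $\rho^{1-2l}$ and centers $k_B$. With a large constant $T$, put
\[
S_B=\{p\in\Lambda_Q:\ |h(k_B+p)-\lambda|\le T\}.
\]
Split $S_B$ into classes by joining points at distance at most $3R^2$. A \emph{cluster} $\cC$ is the $R^2$-neighborhood of a class in $\Lambda_Q$. By Lemma \ref{geom}, its diameter and cardinality are at most $\rho^{C\theta}$. The potential $W$ does not couple different clusters.

Let $H_\cC(k)$ be the compression of $H_W(k)$ to $\cC$, and $N_\cC$ its counting function. Let $n_B$ be the number of $p$ outside all clusters with $h(k_B+p)<\lambda$. Define
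\[
N_*(E,k)=n_B+\sum_\cC N_\cC(E,k),\qquad k\in B.
\]

\begin{lemma}\label{schur}
For $|E-\lambda|\le1/2$,
\[
N_W(E-\rho^{-\varkappa},k)\le N_*(E,k)\le N_W(E+\rho^{-\varkappa},k).
\]
\end{lemma}

\begin{proof}
For $k\in B$, $|E-\lambda|\le1$ and $p\notin S_B$, the number $h(k+p)-E$ has modulus at least $4C_0$ and the sign of $h(k_B+p)-\lambda$. So the compression of $H_W(k)-E$ to the complement of $S_B$ is invertible, and has as many negative eigenvalues as for $W=0$. The function $N_W(E,k)$ equals this number plus the number of non-positive eigenvalues of the Schur complement $F(E)$ on $S_B$. The same holds for $N_*$, with the Schur complement $F_*(E)$ formed within the union of the clusters.

Expand the inverses in powers of $W$. By \eqref{trig}, the terms with at most $R$ factors $W$ are the same in $F$ and $F_*$. Thus $\|F-F_*\|\le C4^{-R}$. Since $dF/dE\le-I$, the lemma follows.
\end{proof}

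\begin{proof}[Proof of Proposition \ref{first} in case (a)]
(i) All momenta $k+p$ of a cluster lie within $\rho^{C\theta}$ of one vector $\xi$ of length $\rho$. So the derivative of $H_\cC(k)$ in the direction $\xi/\rho$ is at least $c\rho^{2l-1}$. Each eigenvalue of $H_\cC(k)$ therefore lies within $\delta$ of $\lambda$ on a subset of $B$ of measure at most $C\delta|B|$. The clusters of $B$ contain at most $C(\rho Q)^d$ points in all. By Lemma \ref{schur} and \eqref{sand},
\begin{equation}\label{lip}
\beta(\delta)\le C\rho^d(\delta+\rho^{-\varkappa}),\qquad 0<\delta\le1/4 .
\end{equation}
Also $\beta(1)\le C\rho^d$. This gives (i) when $\varkappa$ is large.

(ii) Take $g=\rho^{2l-11/10}$, and define non-resonance using all $b\in\Lambda_Q$ with $0<|b|\le3R^2$. The second condition in \eqref{nr} follows from the first, since $\Sigma\le C/g$. By \eqref{slab}, the resonant set has $\PP$-measure at most $\rho^{-1/10+C\theta}$.

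Call $p\in S_B$ \emph{regular} if $k_B+p$ is within $\rho^{1-2l+\theta}$ of a non-resonant point. Such a $p$ forms a class by itself. For its cluster, $H_\cC(k)=H_\cB(k+p)$ with $\cB=\{b\in\Lambda_Q:0<|b|\le R^2\}$, a set which does not depend on $B$. By Lemma \ref{pert}, all jumps of $N_\cC(\lambda,\cdot)$ inside $B$ are convex. Each good $\xi_0$ produces such a jump at $\xi_0+te_1$, unless this point lies on a face of a cube. That happens only for a null set of $z$, since the surface is strictly convex. Distinct good points produce distinct jumps. So the regular clusters contribute at least $0.9Z$ to $\Phi(N_*(\lambda,\cdot))$.

If $p\in S_B$ is not regular, then $B+p$ lies within $C\rho^{1-2l}$ of the sphere and projects radially into the resonant set. The cubes $B+p$ are disjoint. Comparing volumes, there are at most
\[
\rho^{d-1-1/10+C\theta}\,\rho^{(2l-1)(d-1)}
\]
such pairs $(B,p)$. On each line, $N_\cC(\lambda,\cdot)$ has variation at most $2l\,\#\cC$, which is the degree of $\det(H_\cC-\lambda)$ in $t$. The base of $B$ has measure at most $C\rho^{(1-2l)(d-1)}$. So the remaining clusters contribute $O(\rho^{d-1-1/10+C\theta})=o(Z)$. By additivity, $\Phi(N_*(\lambda,\cdot))\ge0.8Z$.

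Finally, fold $N_*(\lambda,\cdot)$ to the cell of $f_{2L_0}$. By Lemma \ref{schur}, \eqref{fL} and \eqref{lip}, the two functions differ by at most $C\rho^{d-\varkappa}$ in $L_1$. Their size and complexity are at most $\rho^C$, with $C$ independent of $\varkappa$. For large $\varkappa$, \eqref{stab} shows that their indices differ by at most $1$.
\end{proof}

\subsection{Bounded potentials}

\begin{proof}[Proof of Proposition \ref{first} in case (b)]
Comparison with $V=0$ gives $\beta(1)\le C\rho^{d-2l}$. Part (i) follows from \eqref{sb}.

For (ii), let $W=W_{2L_0}$, so that $Q\le C\rho^s$. We apply Lemma \ref{comp} to $f=f_{2L_0}$ and $F=N_W(\lambda,\cdot)$. By \eqref{fL} and \eqref{sand}, $\|f-F\|_1\le L_0^{-A}$. For large $A$ the error term in that lemma is at most $1$. It suffices to prove $G\ge0.9Z$ and $\cV\le1.1Z$.

\emph{The convex jumps.} Take $\cB=\Lambda_Q\setminus\{0\}$ and $g=\rho^{2l-d(1+s)-\theta}$. In the first case of \eqref{slab}, with $x=g$, the sum over $b$ is at most $Cg\rho^{d-2l}Q^d\le C\rho^{-\theta}$. In the second case $u\le C\rho^{-\theta}(\rho Q)^{-2}$. Divide the $b$ into annuli of width $1/Q$, each with at most $C\rho Q$ points. Use the bound $u^{1/2}$ on the annuli adjacent to $|b|=2\rho$, and the other bound on the rest. The sum is at most $C\rho Qu^{1/2}+C(\rho Q)^2u\le C\rho^{-\theta/2}$. So the first condition in \eqref{nr} fails with probability $o(1)$.

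By \eqref{slab} again, for every $b\ne0$,
\[
\int_{\Delta_b\ge g}\frac{d\PP}{\Delta_b}\le\int_g^\infty\PP\{\Delta_b\le x\}\frac{dx}{x^2}\le C\rho^{1+s-2l+\theta/2}.
\]
By \eqref{sb}, this is at most $\rho^{-2\theta}g^2/\lambda$. Since $\sum|\hat W(b)|^2\le C$, Chebyshev's inequality shows that the second condition also fails with probability $o(1)$.

By Lemma \ref{pert}, each good $\xi_0$ gives a convex jump of $F$. By \eqref{nr}, these jumps are distinct modulo $\Lambda_Q$. Covering the sphere by balls of radius $cr$, we see that they lie on at most $\rho^C$ graphs. Thus $G\ge0.9Z$.

\emph{The variation.} Fix $z$. By \eqref{det}, a jump of $F$ of size $J$ is a zero of $t\mapsto D_\lambda(t,z)$ of order at least $|J|$. We count the zeros in one period of a strip $|\im t|<y$.

First let $W=0$. For small $y/\rho$ we have $|h(\xi)-\lambda|\ge c\rho^{2l-2}|\xi\cdot\xi-\rho^2|$ in the strip. So the zeros are the roots of $\xi\cdot\xi=\rho^2$ on the lines $(0,z)+p+\C e_1$. A line at distance $a$ from the origin carries two roots
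\[
t_\pm=t_0\pm\sqrt{\rho^2-a^2}\,/|e_1|,\qquad t_0\in\R .
\]
At most $C(\rho Q)^{d-1}$ lines have $a\le2\rho$. Fix a small $\eps_0$. We can choose $y\in[\eps_0\rho,2\eps_0\rho]$ at distance at least $c\rho(\rho Q)^{1-d}$ from all the numbers $|\im t_\pm|$. For $\im t=\pm y$, one of the factors $|t-t_\pm|$ is at least $y$. Hence on these two lines
\[
\|(H_0(t,z)-\lambda)^{-1}\|\le C\rho^{-2l}(\rho Q)^{d-1}=o(1).
\]
So the determinant for the potential $\alpha W$, $0\le\alpha\le1$, has no zeros on the boundary of the strip. By periodicity and the argument principle, its number of zeros does not depend on $\alpha$. This number is at most twice the number of lines with $a^2<\rho^2+y^2|e_1|^2$. Integration in $z$ gives $\cV\le(1+C\eps_0^2)Z\le1.1Z$.
\end{proof}

\section{The $n$-th Step of Approximation. Density of States}\label{S4}

The goal of this section is the estimate
\begin{equation}\label{weg}
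\beta_\lambda(e^{-L})\le L^{-A}.
\end{equation}

\subsection{High energies}
In the next lemma, norms and the mean $\langle u\rangle$ are taken over $[0,1]^d$. It is proved in Appendix \ref{A2}.

\begin{lemma}\label{conc}
Let $2\le m<\infty$, and let $Y$ be large depending on $m$ and $d$. Let $D$ be holomorphic and $\Z^d$-periodic for $\max_i|\im x_i|\le Y$, and put $u=\log|D|$. Suppose $u\le M'$ everywhere, and $u\ge-M'$ on a subset of $[0,1]^d$ of measure at least $1/2$. Then
\[
\|u-\langle u\rangle\|_{m}\le C_mM'/Y .
\]
\end{lemma}

\begin{proposition}\label{high}
Assume the hypotheses of Theorem \ref{T1}, and let $A>2+d/\eta$. For all large $\rho$, \eqref{weg} holds with $\lambda=\rho^{2l}$ for every $L\ge L_0$.
\end{proposition}

\begin{proof}
At the $n$-th step we treat $2^{n-1}L_0\le L<2^nL_0$. Thus we may assume \eqref{weg} on $[L_0,L/2]$. Let $W=W_{2L}$, $Q=Q_{2L}$ and $\delta=e^{-L/2}$. We use the normalized measure on $K_Q$.

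The set of $k$ with an eigenvalue within $\delta$ of $\lambda$ has measure at most
\[
Q^d\beta(2\delta)\le CL^{d/\eta}\beta(e^{-L/4})\le1/4 .
\]
The last inequality is Proposition \ref{first}(i) if $L\le4L_0$, and the induction hypothesis otherwise. Next, the mean of $\sum_j\log_+\bigl(1/\max(|\lambda_j(k)-\lambda|,\delta)\bigr)$ equals
\[
Q^d\int_\delta^1\beta_W(x)\frac{dx}x\le Q^d\Bigl(C\rho^d+\int_0^{L/2}\beta(e^{-x})\,dx\Bigr)\le C(\rho Q)^d .
\]
The constant does not depend on $n$, since $\int_{L_0}^\infty x^{-A}dx\le1$. By Chebyshev's inequality and \eqref{det}, there is a set $\Omega$ of measure at least $1/2$ on which
\[
\min_j|\lambda_j(k)-\lambda|>\delta,\qquad \log|D_\lambda(k)|\ge-CM\log\rho .
\]

Let $\delta_1=e^{-3L/4}$. By \eqref{det}, and since $M\le L^C$,
\begin{equation}\label{diff}
\chi(k):=\log\frac{|D_{\lambda+i\delta_1}(k)|}{|D_\lambda(k)|}
=\frac12\sum_{\lambda_j\le5\lambda}\log\Bigl(1+\frac{\delta_1^2}{(\lambda_j(k)-\lambda)^2}\Bigr)+O(1).
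\end{equation}
In particular, $\chi=O(1)$ on $\Omega$. Lemma \ref{conc} therefore applies to both determinants, with $x=Qk$, $Y=c\rho Q$ and $M'=CM\log\rho$. It bounds $\|\chi-\langle\chi\rangle\|_m$, and restriction to $\Omega$ then bounds $\langle\chi\rangle$. We get
\[
\|\chi\|_m\le C_m(\rho Q)^{d-1}\log\rho\le C_mL^{1-\eps}.
\]
Here $\eps>0$ is fixed. We used \eqref{s}, $\rho\le L^{1/(s\eta)}$ and $Q\le CL^{1/\eta}$.

If $H_W(k)$ has an eigenvalue within $2e^{-L}$ of $\lambda$, then $\chi(k)\ge L/5$ by \eqref{diff}. The set of such $k$ has measure at most $(5C_mL^{-\eps})^m$. Each of them has at most $C(\rho Q)^d$ such eigenvalues. Hence
\[
\beta(e^{-L})\le\beta_W(2e^{-L})\le C\rho^d(5C_mL^{-\eps})^m .
\]
Fix $m$ with $m\eps>A+1+d/(s\eta)$. For large $\rho$ this gives \eqref{weg}, uniformly in $n$.
\end{proof}

\subsection{All energies}
We use Cartan's estimate \cite[Lecture 11]{Le} in the following form. Let $F$ be holomorphic for $|\zeta|\le6r$, with $|F|\le e^{M}$ and $|F(0)|\ge e^{-M}$. Then for $0<\alpha<1/2$ we have $|F|\ge\alpha^{CM}$ in $|\zeta|\le r$, outside disks of total radius $\alpha r$.

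\begin{proposition}\label{all}
Assume the hypotheses of Theorem \ref{T2}. For every $A$ and every bounded interval $I$, \eqref{weg} holds for all $\lambda\in I$ and all large $L$.
\end{proposition}

\begin{proof}
In this proof constants may depend on $A$ and $I$, and $\rho$ is not tied to $\lambda$. Let $W=W_{2L}$ and $Q=Q_{2L}$. We shall find a large $\tau$ and a point $k^*\in\C^d$ such that, for a fixed $\eps>0$,
\begin{equation}\label{pt}
(\tau Q)^d\le L^{1-\eps},\qquad |k^*|\le C\tau,\qquad \|(H_W(k^*)-\lambda)^{-1}\|\le L^C .
\end{equation}

Suppose this is done, and take $\rho=C\tau$ with $C$ large. At $k^*$ all $|1-w_j|\ge L^{-C}$, and at most $CM$ of the $w_j$ exceed $1/2$ in modulus. So $\log|D_\lambda(k^*)|\ge-CM\log L$. Apply Cartan's estimate in each of the $d$ coordinates in turn, on disks of radius $c\rho$, with $\alpha$ a large negative power of $L$. We obtain
\[
\log|D_\lambda(k)|\ge-CM(\log L)^{d+1}
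\]
for all real $k\in K_Q$ outside a set of measure $L^{-A-1}$. For these $k$, \eqref{det} and \eqref{pt} show that no eigenvalue is within $2e^{-L}$ of $\lambda$. Hence $\beta(e^{-L})\le ML^{-A-1}\le L^{-A}$.

\emph{The case $\eta>2d$.} Following \cite{Th}, fix $\gamma\in\Gamma\setminus\{0\}$ and put
\[
k^*=\Bigl(\frac{\pi}{Q|\gamma|^2}+i\tau\Bigr)\gamma,\qquad \tau=C_1L^{1/\eta}.
\]
Since $p\cdot\gamma\in2\pi\Z/Q$, we have $|\im\,(k^*+p)\cdot(k^*+p)|\ge2\pi\tau/Q$ for all $p\in\Lambda_Q$. For large $C_1$ the resolvent has norm at most $1$, and \eqref{pt} holds.

\emph{The case of smooth $V$ and $\eta>d$.} Let $\tau=L^\theta$, with $\theta$ so small that the first condition in \eqref{pt} holds, and let $R=\tau^{1/(4d)}$. As in \eqref{trig}, take $W'$ with frequencies at most $R$, with period $Q'\le(\log L)^C$ dividing $Q$, and with $\|V-W'\|_\infty\le L^{-\varkappa}$. Fix a unit vector $\nu$ with $|\nu\cdot b|\ge c|b|^{-d}$ on $\Gamma^*\setminus\{0\}$. Let $k=(x+i\tau)\nu$, where $0\le x\le1$.

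With a large constant $T$, let $S$ be the set of $p\in\Lambda_Q$ for which $\xi=k+p$ satisfies $|\xi\cdot\xi|\le T$. For these points $|\re\xi\cdot\nu|\le T/2\tau$. The choice of $\nu$ then gives
\[
|h(\xi+b)|\ge\tau^{1/3}\qquad(b\in\Lambda_{Q'},\ 0<|b|\le3R^2).
\]
By the expansion used in Lemma \ref{schur}, the Schur complement of $H_{W'}(k)-\lambda$ on $S$ differs from a diagonal matrix by $O(4^{-R})$. The diagonal entry $F_p(x)$ is the Schur complement on $\{0\}$ of $H_\cB(\xi)-\lambda$, formed with $W'$ and $\cB=\{b\in\Lambda_{Q'}:0<|b|\le R^2\}$.

For fixed $p$, the values of $x$ with $p\in S$ lie in an interval of length $T/\tau$. In its complex $(100T/\tau)$-neighborhood, $F_p$ is holomorphic and bounded. There $F_p=h(\xi)+O(1)$, with an error independent of $T$. At the real points at distance $2T/\tau$ from the interval we have $|\im\xi\cdot\xi|\ge4T$, so $|F_p|\ge1$. By Cartan's estimate, $|F_p|\ge L^{-\varkappa/2}$ on the interval outside a set of measure $CL^{-c\varkappa}$, with $c$ independent of $\varkappa$.

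Only $C(\tau Q)^d\le L$ indices $p$ occur. So for large $\varkappa$, one value of $x$ avoids all the exceptional sets. At this point $\|(H_{W'}(k)-\lambda)^{-1}\|\le CL^{\varkappa/2}$. The same bound holds for $W$, since $\|W-W'\|_\infty\le2L^{-\varkappa}$. This proves \eqref{pt}.
\end{proof}

\section{Proof of the Bethe--Sommerfeld Property}\label{S5}

\begin{proposition}\label{BS}
Under the hypotheses of Theorem \ref{T1}, every sufficiently large $\lambda$ belongs to $\sigma(H)$.
\end{proposition}

\begin{proof}
Fix a large $A$, and then let $\lambda=\rho^{2l}$ be large. Propositions \ref{first} and \ref{high} give $\Phi(f_{2L_0})\ge c\rho^{d-1}$.

Let $L\ge2L_0$, and fold $f_L$ to the cell of $f_{2L}$. This does not change its index. By \eqref{WL}--\eqref{sand} and \eqref{fL}, the two functions differ in $L_1$ by at most $C\beta(e^{-L/2})$. Their size and complexity are at most $L^C$. By \eqref{stab} and \eqref{weg},
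\[
|\Phi(f_{2L})-\Phi(f_L)|\le L^C(L/2)^{-A/8}\le L^{-1}.
\]
Summing over $L=2^nL_0$, we find $\Phi(f_L)\ge c\rho^{d-1}-1>0$ for all these $L$ with $n\ge1$.

Thus $f_L$ is not constant. If $(-\Delta)^l+W_L$ had no spectrum in $[\lambda-e^{-L},\lambda+e^{-L}]$, the two sides of \eqref{fL} would equal the same constant. Hence $\operatorname{dist}(\lambda,\sigma(H))\le2e^{-L}$. Let $n\to\infty$.
\end{proof}

\section{Absolute Continuity}\label{S6}

The next proposition holds for every $\eta>0$ and $d\ge1$.

\begin{proposition}\label{ac}
There is $A_0$ with the following property. Let $I$ be a bounded open interval, and suppose \eqref{weg} holds with $A=A_0$ for all $\lambda\in I$ and all $L\ge L(I)$. Then the spectrum of $H$ in $I$ is purely absolutely continuous.
\end{proposition}

\begin{proof}
The translates of a Gaussian span a dense subspace of $L_2(\R^d)$. Let $\psi$ be one of them, $\mu$ its spectral measure, and $\chi\in C_0^\infty(I)$ a real function. Let $\varphi$ be an even, smooth, compactly supported probability density on $\R$, and $\varphi_\delta(E)=\delta^{-1}\varphi(E/\delta)$. We claim that for small $\delta=e^{-L}$,
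\begin{equation}\label{cauchy}
\|(\chi\mu)*(\varphi_\delta-\varphi_{\delta/2})\|_{L_1}\le L^{-2}.
\end{equation}
This is summable over $\delta=2^{-n}$. It implies that $(\chi\mu)*\varphi_{2^{-n}}$ converges in $L_1$, so that $\chi\mu$ is absolutely continuous.

By duality, we must estimate $\langle\psi,F(H)\psi\rangle$ for
\[
F=\chi g,\qquad g=f*(\varphi_\delta-\varphi_{\delta/2}),\qquad \|f\|_\infty\le1 .
\]
We have $|g|\le2$, and $g=\Theta'$ with $|\Theta|\le C\delta$. Also $\int|t\hat F(t)|\,dt=O(\delta^{-2})$, so $F$ is operator Lipschitz with constant $O(\delta^{-2})$.

Fix $\rho\ge2$ with $I\subset(-\infty,\rho^{2l})$. Apply Lemma \ref{model} with $4L$ in place of $L$, with $W=W_{4L}$, and with $\psi_k=(\hat\psi(k+p))_p$. For large $L$ we have $X\le L^{2+1/\eta}$. Replacing $V$ by $W$, and then $H_W(k)$ and $\psi_k$ by $\cM(k)$ and $v(k)$, costs $O(X^C\delta^2)$. We are left with at most $X^C$ integrals over cubes, of the form
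\begin{equation}\label{int}
\int g(\mu_j(k))\,\chi(\mu_j(k))\,m_j(k)\,dk .
\end{equation}
Here $m_j(k)$ is the mass at $\mu_j(k)$ of the spectral measure of $v(k)$, divided by the multiplicity. The mass is minus a residue of the rational function $\langle v,(\cM-\zeta)^{-1}v\rangle$. So $m_j$ has size and complexity at most $X^C$.

Discard the null set where $\mu_j$ is not $C^1$, and the set where $\mu_j\notin I$. Split the rest into $\Omega_0,\dots,\Omega_d$. On $\Omega_0$ all partial derivatives of $\mu_j$ have modulus at most $\delta^{1/2}$. On $\Omega_i$, $i\ge1$, the $i$-th one is the first that is larger.

A line parallel to $e_i$ meets $\Omega_i$ in at most $X^C$ points and intervals, on each of which $\mu_j$ and $a=m_j/\partial_i\mu_j$ are smooth and monotone. There $|a|\le X^C\delta^{-1/2}$, and the integrand in \eqref{int} equals $\chi(\mu_j)\,a\,\partial_i\Theta(\mu_j)$. Integration by parts shows that $\Omega_i$ contributes $O(X^C\delta^{1/2})$.

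For $\Omega_0$ we bound the set of near-critical values, as in \cite{Y}. Choose a section $\gamma:\mu_j(\Omega_0)\to\Omega_0$ of complexity at most $X^C$, so that $\mu_j(\gamma(E))=E$. Its coordinates are monotone on each of $X^C$ intervals, so its length is at most $X^C$. Differentiation gives $1\le C\delta^{1/2}|\gamma'(E)|$. Thus $\mu_j(\Omega_0)$ consists of at most $X^C$ points and intervals of length at most $X^C\delta^{1/2}$. Since $|\mu_j-\lambda_j|\le\delta^4$, \eqref{sand} gives
\[
|\Omega_0|\le X^C\sup_{\lambda\in I}\beta_\lambda(\delta^{1/4})\le X^C(L/4)^{-A_0}.
\]
The exponents $C$ do not depend on $I$, $\chi$ or $\psi$. A large $A_0$ therefore gives \eqref{cauchy}.
\end{proof}

Theorem \ref{T1} follows from Propositions \ref{BS}, \ref{high} and \ref{ac}, because $L_0$ is bounded on bounded energy intervals. Theorem \ref{T2} follows from Propositions \ref{all} and \ref{ac}.

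\appendix
\section{Appendices}

\subsection{Proof of Lemma \ref{geom}}\label{A1}
Fix $\xi\in S$. For $r\ge\ell$, let $F_r$ be the span of the vectors $b=\xi'-\xi$ with $\xi'\in S$ and $|b|\le r$. These vectors satisfy $|2\xi\cdot b|\le2\ell+r^2$. A basis of $F_r$ chosen among them lies in $\Lambda_Q$, so its Gram determinant is at least $cQ^{-2d}$. By Cramer's rule, the orthogonal projection $P$ onto $F_r$ satisfies $|P\xi|\le(rQ)^C$.

If $\xi'\in S\cap(\xi+F_r)$, then $|P\xi'|^2\le|P\xi|^2+2\ell$. Hence $|\xi'-\xi|\le r_1:=(rQ)^C$. If $S$ has a point farther than $r_1$ from $\xi$, it has one at a distance in $(r_1,r_1+\ell]$. Then $\dim F_{r_1+\ell}>\dim F_r$. Starting from $r=\ell$, this can happen at most $d$ times. \qed

\subsection{Proof of Lemma \ref{conc}}\label{A2}
Subtract $M'$, so that $u\le0$. On the real torus $u\in L_m$, since $D$ is analytic and not identically zero.

First let $d=1$. Let $u_n(y)$ be the Fourier coefficients of $u(\cdot+iy)$, and $a=-u_0(0)$. The function $u_0$ is convex and non-positive, so $u_0(y)\ge2u_0(0)-u_0(-y)\ge-2a$. Hence $|u_n|\le2a$, and the measure $u_0''$ has mass at most $8a/Y$ on $[-Y/2,Y/2]$. Since $\Delta u\ge0$, the measure $u_n''-4\pi^2n^2u_n$ is dominated by $u_0''$. Green's function on $[-Y/2,Y/2]$ gives, for $n\ne0$,
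\[
|u_n(0)|\le\frac{8a}{4\pi|n|Y}+\frac{2a}{\cosh(\pi nY)}\le\frac{Ca}{|n|Y}.
\]
By the Hausdorff--Young inequality, $\|u-\langle u\rangle\|_m\le C_ma/Y$.

For general $d$, let $E_i$ be the mean in $x_i$. The one-dimensional estimate gives $\|u-E_iu\|_m\le C_mY^{-1}\|E_iu\|_m$. The $E_i$ are commuting contractions, so
\[
\|u-\langle u\rangle\|_m\le\sum_i\|u-E_iu\|_m\le dC_mY^{-1}\|u\|_m .
\]
Since $u\ge-2M'$ on half of the torus, $|\langle u\rangle|\le2M'+2\|u-\langle u\rangle\|_m$. Thus $\|u\|_m\le2M'+3\|u-\langle u\rangle\|_m$. For large $Y$ the last term can be absorbed. \qed

\subsection{Proof of Theorem \ref{T3}}
It suffices to treat $d=1$, since we may then take $V(x_1)+\dots+V(x_d)$. We start with a discrete equation, solved by the decimation familiar from hierarchical models \cite{KLS}.

Choose $\vartheta\in(2^\eta,2)$. Put $b_j=3^{\vartheta^j}$, $P_0=1$, $P_j=b_0\cdots b_{j-1}$, and
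\[
\alpha_j=\sum_{i=1}^j\frac2{P_i}+\frac{b_j}{P_j},\qquad \alpha_\infty=\sum_{i=1}^\infty\frac2{P_i}.
\]
Since $\vartheta<2$, we have $|\alpha_j-\alpha_\infty|\le C\exp(-c\vartheta^j)$. Let $a_n=\alpha_j$ if $n$ is an odd multiple of $2^j$, and let $a_0=\alpha_\infty$. Replacing $\alpha_j$ by $\alpha_\infty$ for $j\ge r$ gives a $2^r$-periodic sequence within $C\exp(-c\vartheta^r)$ of $(a_n)$.

Set $u=1$ on $2^J\Z$. For $j=J-1,\dots,0$, extend $u$ to the odd multiples of $2^j$ by
\begin{equation}\label{rule}
u_n=(u_{n-2^j}+u_{n+2^j})/b_j .
\end{equation}
Then $0\le u_n\le1$, and the sum of $u$ over a period is $\prod_{j<J}(1+2/b_j)\le C$. A subsequential limit as $J\to\infty$ is summable, has $u_0=1$, and satisfies \eqref{rule} for all $j$.

Fix $n$ and put $\sigma_j=u_{n-2^j}+u_{n+2^j}$. By \eqref{rule}, $\sigma_j=(2u_n+\sigma_{j+1})/b_j$ as long as $2^{j+1}$ divides $n$. If $n$ is an odd multiple of $2^j$, then $\sigma_j=b_ju_n$. Therefore
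\begin{equation}\label{disc}
u_{n+1}+u_{n-1}=a_nu_n\qquad(n\in\Z).
\end{equation}

Now consider $\Psi''=V\Psi$ on cells of length $5\pi/4+1$. On the first part of each cell, let $V$ be a fixed compactly supported smooth function close to $-1$ in $L_1(0,5\pi/4)$. Its transfer matrix $\mathcal T$ has $\mathcal T_{21}>0$ and $\operatorname{tr}\mathcal T<0$. On the second part, identified with $(0,1)$, put
\[
V=w''/w,\qquad w=\exp\bigl(\kappa\,e^{-1/(x(1-x))}\bigr).
\]
The solutions are $w$ and $w\int_0^xw^{-2}$. So the transfer matrix is $\left(\begin{smallmatrix}1&y\\0&1\end{smallmatrix}\right)$ with $y=\int_0^1w^{-2}$. The map $\kappa\mapsto y$ is a diffeomorphism of $\R$ onto $(0,\infty)$. On the $n$-th cell choose $\kappa$ so that the full transfer matrix has trace $\operatorname{tr}\mathcal T+\mathcal T_{21}y=a_n$.

The $a_n$ lie in a compact subset of $(0,\infty)$. Hence $V$ is smooth and depends on them in a Lipschitz way, so it satisfies \eqref{V} with $q_r=2^r$. The second row of the full transfer matrix is $(\mathcal T_{21},\mathcal T_{22})$ for every $n$. By \eqref{disc}, the Cauchy data
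\[
\Psi=(u_n-\mathcal T_{22}u_{n-1})/\mathcal T_{21},\qquad \Psi'=u_{n-1}
\]
at the left ends of the cells define one solution $\Psi$ on $\R$. It is non-zero and square integrable. \qed

\end{document}
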